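# Mixed-integer polynomial optimization in fixed-parameter time, with optimal accuracy exponent and optimal coresets

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Loera, Hemmecke, Köppe and Weismantel gave an FPTAS for maximizing a non-negative polynomial of degree $D$ over the mixed-integer points of a polytope of fixed dimension $d$. In the known schemes for this problem, the exponent of the input size $\varphi$ grows with $d$. We give a deterministic scheme with running time $(dD)^{O(d)}\varepsilon^{-d/2}\varphi^{O(1)}$. It extends to any number of additional continuous variables that enter linearly. Under the Strong Exponential Time Hypothesis, the constant $1/2$ in the exponent is optimal for such schemes.

We also compute $(51D/\sqrt\varepsilon)^d$ feasible points that contain an $\varepsilon$-optimal solution for every polynomial of degree at most $D$. This size is optimal up to the constant $51$. The proof shows that every compact subset of $\mathbb R^d$ has an optimal polynomial mesh.

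## 1. Introduction

### 1.1 The problem

Let $P\subset\mathbb R^N$ be a rational polytope given by inequalities, and let
$$X=P\cap(\mathbb Z^p\times\mathbb R^{N-p}).$$
We consider
$$\max\{F(x):x\in X\},\qquad F(x)=f(Lx)+c^{\mathsf T}x. \tag{1}$$
Here $L\in\mathbb Q^{d\times N}$, $c\in\mathbb Q^N$, and $f\in\mathbb Q[y_1,\dots,y_d]$ has total degree at most $D$ and is given as a list of monomials. Throughout, $d\ge1$, $D\ge2$ and $0<\varepsilon\le1$. We write $\varphi$ for the encoding length of the input, including $\varepsilon$. As in [9], we assume $\varphi\ge D$.

Put $R=\max_XF-\min_XF$. An *$\varepsilon$-solution* is a point $\hat x\in X$ with
$$\max_XF-F(\hat x)\le\varepsilon R.$$
If $F\ge0$ on $X$, this implies $F(\hat x)\ge(1-\varepsilon)\max_XF$. We call the case $N=d$, $L=I$, $c=0$ the *classical case*.

### 1.2 Previous results

**Approximation schemes.** De Loera, Hemmecke, Köppe and Weismantel [9] gave an FPTAS for the classical case with $d$ fixed and $f$ non-negative. In [10] they obtained $\varepsilon$-solutions for arbitrary $f$.

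The best explicit bounds we know are due to Hildebrand [14]:

- time $(\varphi D/\varepsilon)^{O(d)}$ for pure integer problems;
- time $(\varphi D/\varepsilon)^{O(d(d_c+1))}$ when $d_c$ variables are continuous.

In the pure integer case he also constructs a candidate set that does not depend on $f$. Its size is at most $(\varphi^{O(1)}\max\{D^2,D/\sqrt\varepsilon\})^d$.

For quadratic objectives, Del Pia allows $N$ to vary if $p$ is fixed together with either the rank [11] or, for maximization, the number of positive eigenvalues [12]. For fixed rank $d$ and fixed $p$, the scheme in [11] solves $O(\varepsilon^{-d/2})$ mixed-integer linear programs (MILPs).

**Exact algorithms and hardness.** Integer quadratic programming is polynomial in fixed dimension [1, 24], but W[1]-hard with the dimension as parameter [13]. Degree four is NP-hard already for two integer variables [8]. Knauer, König and Werner [18] showed, under a standard parameterized complexity assumption, that norm maximization has no scheme with running time $\gamma(d)\operatorname{poly}(\varphi,1/\varepsilon)$.

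**Polynomial meshes.** Let $\Pi_n$ be the space of real polynomials of degree at most $n$ in $d$ variables, and write $\|u\|_Y=\max_Y|u|$. An *optimal mesh* of a compact set $Y\subset\mathbb R^d$ is a sequence of sets $S_n\subseteq Y$ with $|S_n|=O(n^d)$ and $\|u\|_Y\le C\|u\|_{S_n}$ for all $u\in\Pi_n$, where $C$ is independent of $n$.

Kroó [19] conjectured that convex bodies have optimal meshes, and Dai and Prymak [7] proved this. Recent papers treat uniformly perfect subsets of the line [22] and, for complex polynomials, quasicircles [23]. For general compact sets, the best bound we know is $O((n\log n)^d)$, due to Bloom, Bos, Calvi and Levenberg [3].

### 1.3 New results

Let $\Gamma$ be a function such that an MILP of size $\varphi$ with $p$ integer variables can be solved in time $\Gamma(p)\varphi^{O(1)}$. Such a function exists by Lenstra [20]. One may take $\Gamma(p)=(p+1)^{O(p)}$: see Kannan [16] and, for convex sets such as the projection onto the integer coordinates, Dadush [5]. In the theorems below, all constants in $O(\cdot)$ are absolute.

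**Theorem 1 (approximation scheme).** A deterministic algorithm finds an $\varepsilon$-solution of (1), or reports $X=\emptyset$, by solving at most
$$3\,(16D^4)^p\left(\frac{25\,dD^2}{\sqrt\varepsilon}\right)^{d}$$
MILPs. Each has $p$ integer variables and size $\varphi^{O(1)}$, and the additional work is $\varphi^{O(1)}$ per MILP. In the classical case the running time is therefore
$$(dD)^{O(d)}\,\varepsilon^{-d/2}\,\varphi^{O(1)}.$$

This removes the dimension from the exponent of $\varphi$ in [9, 10, 14]. For fixed $p$ and $d$, it gives an FPTAS in which both the degree and the number of continuous variables are part of the input. Section 2.4 extends this to convex polynomial constraints and to an added concave quadratic term.

**Theorem 2 (optimal meshes).** For every non-empty compact $Y\subset\mathbb R^d$ and every $n\ge1$, there is $S\subseteq Y$ with
$$|S|\le\binom{4n+d}{d},\qquad \|u\|_Y\le2^{1+d/2}\|u\|_S\quad\text{for all }u\in\Pi_n.$$
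If $Y$ is a finite list of rational points, $S$ can be computed in time polynomial in $2^d$, $\binom{4n+d}{d}$ and the encoding length of $Y$.

Call a finite set $S\subseteq Y$ a *$(D,\varepsilon)$-coreset* of $Y$ if
$$\max_Yf-\max_Sf\le\varepsilon\,(\max_Yf-\min_Yf)\qquad\text{for all }f\in\Pi_D.$$

**Theorem 3 (optimal coresets).**

(a) Every non-empty compact $Y\subset\mathbb R^d$ has a $(D,\varepsilon)$-coreset of size at most $(36D/\sqrt\varepsilon)^d$.

(b) If $X\neq\emptyset$, one can compute at most $(51D/\sqrt\varepsilon)^d$ points of $X$ whose images form a $(D,\varepsilon)$-coreset of $LX$. The time is $\Gamma(p)D^{O(p)}(dD/\varepsilon)^{O(d)}\varphi^{O(1)}$.

(c) For $\varepsilon<1/2$, every $(D,\varepsilon)$-coreset of $[0,1]^d$ has at least $(D/(26\sqrt\varepsilon))^d$ points. The same holds for $\{0,\dots,H\}^d$ when $H$ is large enough.

Compared with the candidate set of [14], the size in (b) is independent of the polytope and has no $D^2$ term.

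The Strong Exponential Time Hypothesis (SETH) [15] states that for every $\delta>0$ there is a $\kappa$ such that $\kappa$-SAT on $\nu$ variables cannot be solved in time $O(2^{(1-\delta)\nu})$.

**Theorem 4 (lower bounds).** Assume SETH. Let $0<\delta<1/2$, and let $\gamma$ be any function. Consider algorithms for the classical case that, given $f\ge0$ on $X$, find $\hat x\in X$ with $f(\hat x)\ge(1-\varepsilon)\max_Xf$.

(a) No such algorithm runs in time $\gamma(d)\,\varepsilon^{-(1/2-\delta)d}\varphi^{o(d)}$. This holds even for $D=2$, with all variables integer or with all variables continuous.

(b) No such algorithm runs in time $\gamma(d,\varepsilon)\,D^{(1-\delta)d}\varphi^{o(d)}$.

Thus the constant $1/2$ in the exponent of Theorem 1 is optimal, and a factor $D^{\Theta(d)}$ is necessary. We do not determine the best constant in that last exponent.

### 1.4 Sources of ideas

Markov's inequality on small cells is used by Piazzon and Vianello [21] and by Hildebrand [14]. Linearization on cells is used by Del Pia [11], following Vavasis. Guessing the residue class of an optimal solution appears in [6]. Our main step toward Theorem 1 is Lemma 6, which shows that the values of a polynomial on $X$ control it on the whole convex hull of each residue class. Its proof uses Maurey's empirical method.

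Bos and Vianello [4] showed that optimal meshes follow from positive quadrature and comparable Christoffel functions. Our main step toward Theorem 2 is to construct suitable weights on an arbitrary compact set (Lemmas 9 and 10). The monomial minimization used there is in the spirit of Zaharjuta [25], and the weight updates resemble those for D-optimal designs.

## 2. The approximation scheme

Put $q=16D^4$. For $a\in\{0,\dots,q-1\}^p$, let
$$X_a=\{x\in X:x_i\equiv a_i \pmod q\text{ for }i\le p\},\qquad Q_a=\operatorname{conv}X_a.$$
If $p=0$ there is a single class.

A *query* maximizes a linear function over the points of $X_a$ that satisfy given linear constraints, or reports that there are none. After substituting $x_i=a_i+qz_i$ for $i\le p$, a query is an MILP with $p$ integer variables. The inequalities in this section use only that $P$ is compact and convex.

### 2.1 Polynomials on the hull of a residue class

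Write $\partial_v$ for the derivative along a vector $v$. Markov's inequality states that $\|h'\|_{[0,1]}\le2D^2\|h\|_{[0,1]}$ for every univariate polynomial $h$ of degree at most $D$.

**Lemma 5.** Let $Q\subset\mathbb R^N$ be compact and convex, let $G$ be a polynomial of degree at most $D$, and let $v\in Q-Q$. Then $\|\partial_v^jG\|_Q\le(4D^2)^j\|G\|_Q$ for all $j\ge1$.

*Proof.* For $x,z\in Q$, Markov's inequality for $t\mapsto G(x+t(z-x))$ gives
$$|\nabla G(x)\cdot(z-x)|\le2D^2\|G\|_Q.$$
Write $v=z-z'=(z-x)-(z'-x)$ with $z,z'\in Q$. This proves the case $j=1$. Since $\partial_vG$ also has degree at most $D$, the general case follows by iteration. ∎

**Lemma 6.** If $X_a\ne\emptyset$, then $\|G\|_{Q_a}\le2\|G\|_X$ for every polynomial $G$ on $\mathbb R^N$ of degree at most $D$.

*Proof.* The average of any $q$ points of $X_a$ lies in $X$. Indeed, it lies in $P$ by convexity, and for $i\le p$ the sum of the $i$-th coordinates is congruent to $qa_i\equiv0\pmod q$.

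Put $M=\|G\|_{Q_a}$ and fix $x\in Q_a$. Choose a finitely supported distribution on $X_a$ with mean $x$, and let $\xi_1,\dots,\xi_q$ be independent samples from it. Define
$$x^{(j)}=\frac{\xi_1+\dots+\xi_j+(q-j)x}{q}\in Q_a\qquad(0\le j\le q).$$
Then $x^{(0)}=x$ and $x^{(q)}\in X$. By Taylor's theorem and Lemma 5,
$$\Bigl|G(x^{(j)})-G(x^{(j-1)})-\tfrac1q\nabla G(x^{(j-1)})\cdot(\xi_j-x)\Bigr|\le\frac{8D^4M}{q^2}.$$
The gradient term has expectation zero, because $\xi_j$ has mean $x$ and is independent of $x^{(j-1)}$. Taking expectations and summing over $j$ gives
$$|\mathbb E\,G(x^{(q)})-G(x)|\le 8D^4M/q=M/2.$$
Hence $|G(x)|\le\|G\|_X+M/2$. Maximizing over $x\in Q_a$ gives $M\le2\|G\|_X$. ∎

Let $F$ be any polynomial of degree at most $D$, with range $R$ on $X$. The polynomial $G=F-\frac12(\max_XF+\min_XF)$ satisfies $\|G\|_X=R/2$. The two lemmas therefore give
$$\|\partial_v^jF\|_{Q_a}\le(4D^2)^jR\qquad(v\in Q_a-Q_a,\ j\ge1). \tag{2}$$

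### 2.2 Cells

**Lemma 7.** Let $s\ge d$ be an integer. With at most $d(d+1)+1$ queries, one can either detect $X_a=\emptyset$ or list at most $(5s)^d$ parallelepipeds $C\subset\mathbb R^d$, called *cells*, that cover $LX_a$ and satisfy
$$C-C\subseteq\frac ds\,L(Q_a-Q_a). \tag{3}$$

*Proof.* Put $Y=LX_a$. One query either finds $y_0\in Y$ or detects emptiness.

Suppose linearly independent vectors $u_1,\dots,u_{i-1}\in Y-y_0$ have been chosen. Compute a basis of the linear functionals that vanish on them, and maximize and minimize each basis element over $Y$. This takes $2(d-i+1)$ queries.

If all these functionals are constant on $Y$, stop and put $r=i-1$. In that case $Y\subseteq y_0+\operatorname{span}(u_1,\dots,u_r)$.

Otherwise, take a non-constant one, $\ell$, and a point $y_i\in Y$ maximizing $|\ell(y-y_0)|$. Put $u_i=y_i-y_0$ and $\ell_i=\ell/\ell(u_i)$. Then
$$\ell_i(u_j)=0\ \ (j<i),\qquad\ell_i(u_i)=1,\qquad|\ell_i(y-y_0)|\le1\ \ (y\in Y).$$
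In particular, $|\ell_i(u_j)|\le1$ for all $i,j$. The whole process uses at most $d(d+1)+1$ queries.

For $k\in\mathbb Z^r$, let
$$C_k=\Bigl\{y_0+\sum_{j=1}^r\frac{k_j+\theta_j}{s}\,u_j:\ \theta\in[0,1]^r\Bigr\}.$$
If $r=0$, this is the single cell $\{y_0\}$. The sets $C_k$ cover $Y$. If $C_k$ meets $Y$, applying $\ell_i$ gives
$$\Bigl|k_i+\sum_{j>i}k_j\ell_i(u_j)\Bigr|\le s+d\le2s\qquad(1\le i\le r).$$
List all $k$ satisfying these inequalities by choosing $k_r,k_{r-1},\dots,k_1$ in turn. There are at most $4s+1\le5s$ choices at each step.

Finally, two points of one cell differ by $\sum_jt_ju_j$ with $\sum_j|t_j|\le d/s$. The set $L(Q_a-Q_a)$ is convex, is symmetric about the origin, and contains every $u_j$. This proves (3). ∎

Call a set $\{x\in X_a:Lx\in C\}$ a *piece*. The pieces cover $X$ and do not depend on $f$. Put $\eta=4dD^2/s$.

**Lemma 8.** Let $j\in\{1,2,3\}$ and $F(x)=f(Lx)+g(x)$, where $f\in\Pi_D$ and $g$ is a polynomial of degree less than $j$. Let $x,x'$ lie in the same piece, and let $\tau$ be the Taylor polynomial of $F$ at $x'$ of order $j-1$. Then
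$$|F(x)-\tau(x)|\le\eta^jR/j!.$$

*Proof.* By Taylor's theorem, $F(x)-\tau(x)=\partial^j_{x-x'}F(z)/j!$ for some $z\in[x',x]\subseteq Q_a$. By (3), $L(x-x')=(d/s)Lv$ for some $v\in Q_a-Q_a$. Since $\deg g<j$, the derivative $\partial_w^jF(z)$ depends on $w$ only through $Lw$. Hence
$$\partial^j_{x-x'}F(z)=(d/s)^j\,\partial_v^jF(z),$$
and (2) gives the claim. ∎

### 2.3 Proof of Theorem 1

Take $s=\lceil4dD^2/\sqrt\varepsilon\,\rceil$. Then $\eta^2\le\varepsilon$ and $s\le5dD^2/\sqrt\varepsilon$. The algorithm is as follows.

1. For each residue $a$, construct the cells of Lemma 7.
2. For each piece, use one query to find a point $x'$ in it. Discard the piece if it is empty.
3. Use a second query to maximize $x\mapsto\nabla F(x')\cdot x$ over the piece.
4. Among the points found in step 3, return one with the largest value of $F$. If there are none, report $X=\emptyset$.

**Correctness.** Consider a piece containing an optimal point $x^*$. Let $\tau$ be the affine Taylor polynomial at its point $x'$, and let $\hat x$ be the point found in step 3. Lemma 8 with $j=2$ gives
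$$F(x^*)\le\tau(x^*)+\tfrac12\varepsilon R\le\tau(\hat x)+\tfrac12\varepsilon R\le F(\hat x)+\varepsilon R.$$

**Number of queries.** Each of the $q^p$ residues uses at most $d(d+1)+1+2(5s)^d\le3(5s)^d$ queries. This gives the stated bound.

**Bit sizes.** After each query, fix the integer coordinates of the answer and move to an optimal vertex of the remaining linear program. Since $P$ is bounded, the answer then has size polynomial in the size of the query's constraints, whatever the objective.

The queries in Lemma 7 have no additional constraints. So all $y_i$, $u_i$ and $\ell_i$ have size $\varphi^{O(1)}$, and sizes do not accumulate from round to round. The indices $k$ of the listed cells also have size $\varphi^{O(1)}$, because $|k_i|\le2s+\sum_{j>i}|k_j|$ implies $|k_i|\le 2^ds$.

Consequently the cell descriptions and all points found in steps 2 and 3 have size $\varphi^{O(1)}$. Since $D\le\varphi$, both $F$ and $\nabla F$ can be evaluated exactly at these points in time $\varphi^{O(1)}$. ∎

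### 2.4 Two extensions

**Corollary.** In each of the following settings, an $\varepsilon$-solution can be found in time polynomial in $\varphi$ and $1/\varepsilon$.

(i) $N=p=d$ is fixed, and $P$ is a rational box intersected with constraints $g_i(x)\le0$. The $g_i$ are convex rational polynomials whose degrees are encoded in unary.

(ii) $p$ and $d$ are fixed, $P$ is a rational polytope of any dimension, and $F(x)=f(Lx)+g(x)$, where $g$ is a concave rational quadratic of any rank.

*Proof.* (i) Linear optimization over the integer points of a convex semialgebraic set of this form is polynomial in fixed dimension, by Khachiyan and Porkolab [17]. This answers the queries. The answers are integer points of the box, so they have polynomial size, and the proof of Theorem 1 applies.

(ii) Use the same pieces, and let $\tau$ be the quadratic Taylor polynomial at $x'$. By Lemma 8 with $j=3$, we have $|F-\tau|\le\varepsilon R/6$ on the piece. Hence the range of $\tau$ on the piece is at most $4R/3$.

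The Hessian of $\tau$ is negative semidefinite on $\ker L$, so it has at most $d$ positive eigenvalues. Del Pia [12, Theorem 1] finds $\varepsilon$-solutions of bounded mixed-integer quadratic maximization problems in time polynomial in the input size and $1/\varepsilon$, when $p$ and the number of positive eigenvalues are fixed. In step 3, apply his algorithm to $\tau$ with accuracy $\varepsilon/2$. The total loss in $F$ is at most
$$\frac\varepsilon2\cdot\frac{4R}3+2\cdot\frac{\varepsilon R}6=\varepsilon R.\qquad∎$$

## 3. Optimal meshes on every compact set

After scaling, we may assume $Y\subseteq[-1,1]^d$. A *weight* is a finitely supported function $w:Y\to[0,\infty)$. For a polynomial $u=\sum_\alpha u_\alpha y^\alpha$, define
$$|u|_w^2=\sum_\alpha u_\alpha^2+\sum_{y\in Y}w(y)u(y)^2.$$
Let $v_m(y)=(y^\alpha)_{|\alpha|\le m}$. In the monomial basis of $\Pi_m$, this norm has Gram matrix
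$$G_m=I+\sum_yw(y)\,v_m(y)v_m(y)^{\mathsf T}.$$
The associated reciprocal Christoffel function is
$$K_m(z)=v_m(z)^{\mathsf T}G_m^{-1}v_m(z)=\max\{u(z)^2:u\in\Pi_m,\ |u|_w\le1\}>0.$$
Both $G_m$ and $K_m$ depend on $w$.

### 3.1 A determinant inequality

**Lemma 9.** For every weight, $\det G_{2n}\le(\det G_n)^{2^d}$.

*Proof.* Order the monomials by total degree, breaking ties lexicographically. Let $h_\alpha$ be the minimum of $|u|_w^2$ over all polynomials of the form
$$u=y^\alpha+(\text{a linear combination of earlier monomials}).$$
Gram–Schmidt orthogonalization gives $\det G_m=\prod_{|\alpha|\le m}h_\alpha$. Each $h_\alpha$ is at least $1$, because the coefficient of $y^\alpha$ is $1$.

Multiplication by a monomial $y^\beta$ preserves the order of monomials and the sum of squared coefficients. It does not increase absolute values on $Y$. Therefore $h_{\alpha+\beta}\le h_\alpha$. In particular, $h_\alpha\le h_{\lfloor\alpha/2\rfloor}$, where the floor is taken coordinatewise.

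The map $\alpha\mapsto\lfloor\alpha/2\rfloor$ sends $\{|\alpha|\le2n\}$ into $\{|\beta|\le n\}$ and is at most $2^d$-to-one. Since all $h_\beta\ge1$,
$$\prod_{|\alpha|\le2n}h_\alpha\le\prod_{|\beta|\le n}h_\beta^{2^d}.\qquad∎$$

Thus the potential
$$\Psi(w)=2^d\ln\det G_n-\ln\det G_{2n}$$
is non-negative for every weight $w$.

### 3.2 Balancing two degrees

**Lemma 10.** For every weight $w_0$, there is a weight $w\ge w_0$ such that
$$K_{2n}(z)\le2^{d+1}K_n(z)\qquad\text{for all }z\in Y. \tag{4}$$
It is obtained from $w_0$ by at most $7\Psi(w_0)$ updates, each at a single point.

*Proof.* Start with $w=w_0$. Suppose (4) fails at $z$. Let $t$ be the integer power of $2$ for which $\sigma=tK_{2n}(z)$ lies in $(1/2,1]$. Increase $w(z)$ by $t$.

By the matrix determinant lemma, $\det G_m$ is multiplied by $1+tK_m(z)$, with $K_m$ evaluated before the update. The change in $\Psi$ is therefore
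$$2^d\ln(1+tK_n(z))-\ln(1+\sigma)\ \le\ \frac\sigma2-\ln(1+\sigma)\ \le\ \frac14-\ln\frac32\ <\ -\frac17.$$
The first inequality uses the failure of (4). The second uses that $\sigma/2-\ln(1+\sigma)$ decreases on $[0,1]$.

Since $\Psi$ stays non-negative, the process stops after at most $7\Psi(w_0)$ updates. At that point (4) holds. ∎

### 3.3 Proof of Theorem 2

**The initial weight.** Choose $Y_0\subseteq Y$ such that the vectors $v_{2n}(y)$, $y\in Y_0$, form a basis of $\operatorname{span}\{v_{2n}(y):y\in Y\}$. Two polynomials in $\Pi_{2n}$ that agree on $Y_0$ then agree on $Y$.

Let $V$ be the matrix with these basis vectors as rows, and let $B=V^{\mathsf T}(VV^{\mathsf T})^{-1}$. Let $\Lambda$ be the sum of the squared entries of $B$, rounded up to an integer. Put $w_0=\Lambda$ on $Y_0$ and $w_0=0$ elsewhere. Let $w\ge w_0$ be the weight given by Lemma 10.

For $g\in\Pi_{2n}$, let $\tilde g$ be the polynomial with coefficient vector $B\,(g(y))_{y\in Y_0}$. Since $VB=I$, it agrees with $g$ on $Y_0$, and hence on $Y$. Moreover,
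$$\sum_\alpha\tilde g_\alpha^2\le\Lambda\sum_{y\in Y_0}g(y)^2\le\sum_yw(y)g(y)^2.$$
Thus $|\tilde g|_w^2\le2\sum_yw(y)g(y)^2$. By the definition of $K_{2n}$,
$$g(z)^2\le2K_{2n}(z)\sum_yw(y)g(y)^2\qquad(g\in\Pi_{2n},\ z\in Y). \tag{5}$$

**The mesh.** Apply Carathéodory's theorem for cones to the vector $\sum_yw(y)v_{4n}(y)$. It gives a weight $w'$, whose support $S\subseteq Y$ has at most $\binom{4n+d}{d}$ points, such that
$$\sum_yw'(y)h(y)=\sum_yw(y)h(y)\qquad(h\in\Pi_{4n}). \tag{6}$$

Let $u\in\Pi_n$ and $z\in Y$. Choose $b\in\Pi_n$ with $|b|_w=1$ and $b(z)^2=K_n(z)$. Apply (5) to $g=ub$, and then use (6) twice:
$$
\begin{aligned}
u(z)^2K_n(z)&\le2K_{2n}(z)\sum_{y\in S}w'(y)u(y)^2b(y)^2\\
&\le2K_{2n}(z)\,\|u\|_S^2\sum_yw(y)b(y)^2\\
&\le2K_{2n}(z)\,\|u\|_S^2.
\end{aligned}
$$
By (4), $u(z)^2\le2^{d+2}\|u\|_S^2$, as required.

**Computation.** Suppose $Y$ is a finite rational set. Then $Y_0$ and $\Lambda$ are found by Gaussian elimination. Since $\det G_{2n}\ge1$, Hadamard's inequality gives
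$$\Psi(w_0)\le2^d\binom{n+d}{d}\ln(1+\Lambda|Y_0|).$$
So the number of updates is polynomial in the stated parameters.

Let $W$ be the current total weight. Testing the constant polynomial, and using $G_{2n}\succeq I$, gives
$$\frac1{1+W}\le K_{2n}(z)\le\binom{2n+d}{d}.$$
Each increment $t$ is therefore a power of $2$ between $\frac12\binom{2n+d}{d}^{-1}$ and $1+W$. In particular, $1+W$ at most doubles in each update, and all weights have polynomial bit length.

Condition (4) is checked at every point of $Y$ by exact linear algebra. Finally, $w'$ is a basic feasible solution of the linear system (6) with $w'\ge0$, which can be found in polynomial time. ∎

**Remark (complex polynomials).** Optimal meshes also exist on every compact $Y\subset\mathbb C^d$. Scale $Y$ into the unit polydisc. Lemmas 9 and 10 and inequality (5) hold unchanged with Hermitian forms.

In place of (6), use the theorem of Batson, Spielman and Srivastava [2]. For a real function space of dimension $m$ and a weight $w$, it gives a weight $w'$ on at most $4m$ points such that $\sum wh^2\le\sum w'h^2\le9\sum wh^2$ for every $h$ in the space. Apply it to the real parts of complex polynomials of degree at most $2n$; this space also contains their imaginary parts. The same computation gives a mesh of at most $8\binom{2n+d}{d}$ points with constant $3\cdot2^{1+d/2}$.

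## 4. Proof of Theorem 3

**(a)** Put $k=\lceil2d/\sqrt\varepsilon\,\rceil\le3d/\sqrt\varepsilon$, and take $S$ from Theorem 2 with $n=kD$. Then
$$|S|\le\bigl(e(4n/d+1)\bigr)^d\le(13eD/\sqrt\varepsilon)^d\le(36D/\sqrt\varepsilon)^d.$$

Let $f\in\Pi_D$, and put $a=\min_Sf$ and $b=\max_Sf$. If $a=b$, then $f-a$ vanishes on $S$ and hence on $Y$, and there is nothing to prove.

Otherwise let $g=(2f-a-b)/(b-a)$, so that $\|g\|_S=1$. Let $T_k$ be the Chebyshev polynomial of degree $k$. Then $T_k\circ g\in\Pi_n$ and $\|T_k\circ g\|_S\le1$. Hence $\|T_k\circ g\|_Y\le2^{1+d/2}$.

On the other hand, $T_k(x)\ge\frac12(x+\sqrt{x^2-1})^k$ for $x\ge1$, and $1+2t\ge3^t$ for $0\le t\le1$. Therefore
$$T_k(1+2\varepsilon)\ge\tfrac12(1+2\sqrt\varepsilon)^k\ge\tfrac12\,3^{k\sqrt\varepsilon}\ge\tfrac12\,9^d>2^{1+d/2}.$$
Since $T_k$ is increasing on $[1,\infty)$, we get $g<1+2\varepsilon$ on $Y$. Thus $\max_Yf\le b+\varepsilon(b-a)$, which proves (a).

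**(b)** Construct the pieces of Section 2 with $s=\lceil8dD^2/\varepsilon\rceil$, so that $\eta\le\varepsilon/2$. Choose one point in each non-empty piece. By Lemma 8 with $j=1$ and $g=0$, the images of these points form a $(D,\varepsilon/2)$-coreset $Y_1$ of $LX$. It has at most $q^p(5s)^d$ points, each of size $\varphi^{O(1)}$.

Use the construction in (a) and the algorithm of Theorem 2 to compute a $(D,\varepsilon/2)$-coreset $S$ of $Y_1$. The two errors add, so $S$ is a $(D,\varepsilon)$-coreset of $LX$. Its size is at most $(36\sqrt2\,D/\sqrt\varepsilon)^d\le(51D/\sqrt\varepsilon)^d$. Output one stored preimage of each point of $S$. Both stages run within the stated time.

**(c)** Put $k=\lfloor D/2\rfloor+1$, so that $k\ge2$ and $k\ge D/2$. The Fejér kernel
$$\phi(\theta)=\left(\frac{\sin k\theta}{k\sin\theta}\right)^2,\qquad0\le\theta\le\pi/2,$$
is a polynomial of degree $k-1$ in $\sin^2\theta$. It takes values in $[0,1]$, and $\phi(0)=1$.

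If $\theta\ge\pi/(2k)$, then $\phi(\theta)\le(k\sin\frac\pi{2k})^{-2}\le\frac12$.

If $\theta\le\pi/(2k)$, concavity of the sine gives $\sin(k\theta/2)\le(k/2)\sin\theta$. By the double-angle formula,
$$\phi(\theta)\le\cos^2(k\theta/2)\le1-(k\theta/\pi)^2.$$
So for $\varepsilon<1/2$, the inequality $\phi(\theta)\ge1-\varepsilon$ forces $\sin\theta\le\theta\le2\pi\sqrt\varepsilon/D$.

Let $S$ be a $(D,\varepsilon)$-coreset of a compact set $Y\subseteq[0,1]^d$, and let $z\in Y$. Substituting $\sin^2\theta=\|y-z\|_2^2/d$ into $\phi$ gives a polynomial in $y$ of degree $2(k-1)\le D$. Its values on $Y$ lie in $[0,1]$, and its value at $z$ is $1$. Hence $S$ contains a point within distance $2\pi\sqrt{d\varepsilon}/D$ of $z$.

A ball of radius $\rho$ has volume at most $(2\pi e/d)^{d/2}\rho^d$, and $2\pi\sqrt{2\pi e}<26$. For $Y=[0,1]^d$, comparing volumes gives $|S|\ge(D/(26\sqrt\varepsilon))^d$.

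For $Y=H^{-1}\{0,\dots,H\}^d$, the balls cover the cube once their radius is increased by $\sqrt d/H$. Since the numerical inequality above is strict, the same bound holds for large $H$. Rescaling gives the claim for $\{0,\dots,H\}^d$. ∎

## 5. Proof of Theorem 4

Fix $\kappa$, and consider a $\kappa$-CNF formula on $\nu$ variables with no empty or repeated clauses. We show that either hypothetical algorithm decides satisfiability in time $O(2^{(1-\delta/2)\nu})$. Since $\delta$ does not depend on $\kappa$, this contradicts SETH.

In both reductions the dimension is a constant depending on $\kappa$, $\delta$ and the algorithm. Factors written $\operatorname{poly}(\nu)$ may depend on these constants.

### Part (a)

**Construction.** Let $r=\lceil1/\delta\rceil$, and let $k$ be a large constant. After adding a bounded number of dummy variables, assume $\nu=krb$ for an integer $b\geq1$. Put $H=2^b$. Split the Boolean variables into $k$ equal blocks, and identify the assignments of each block with $A=\{0,\dots,H-1\}^r$.

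For each block $j$, introduce variables $(u_j,w_j)\in\mathbb R^r\times\mathbb R$. Thus $d=k(r+1)$. Write $e_j$ as an abbreviation for $w_j-\|u_j\|_2^2$. Impose the following constraints.

1. For each $j$: $u_j\in[0,H-1]^r$ and $w_j\le rH^2$.
2. For each $j$ and each $a\in A$:
$$e_j\ge\sum_{i=1}^r(u_{ji}-a_i)(a_i+1-u_{ji}).$$
3. For each clause, with $J$ the set of blocks that it meets, and each tuple $(a^{(j)})_{j\in J}\in A^J$ that falsifies it:
$$\sum_{j\in J}\bigl(e_j+\|u_j-a^{(j)}\|_2^2\bigr)\ge1.$$

The quadratic terms cancel in constraints 2 and 3, so all constraints are linear. The integer point with all $u_j=0$ and $w_j=1$ is feasible.

For a feasible point, let $\bar u_j\in A$ be a point of $A$ nearest to $u_j$. Use constraint 2 with $a=\lfloor u_j\rfloor$, together with $t(1-t)\ge\min\{t,1-t\}^2$ on $[0,1]$. This gives
$$e_j\ge\|u_j-\bar u_j\|_2^2\ge0. \tag{7}$$
In particular, $w_j\ge0$, so the constraints define a polytope.

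Put $E=\sum_je_j$ and $M=krH^2$. The quadratic objective $f=M-E$ takes values in $[0,M]$ on the polytope.

**Correctness.** A satisfying assignment, with $w_j=\|u_j\|_2^2$, gives a feasible integer point with $f=M$.

If the formula is unsatisfiable, then for every feasible real point the assignment $(\bar u_j)_j$ falsifies some clause. Constraint 3 and (7) give $1\le2E$, so $f\le M-\frac12$.

A $(1-\varepsilon)$-approximation with $\varepsilon=1/(4M)$ therefore decides satisfiability, whichever variables are required to be integral.

**Running time.** The size of the instance and the time to build it are at most
$$H^{r\kappa}\operatorname{poly}(\nu)=2^{\kappa\nu/k}\operatorname{poly}(\nu).$$
Since $d=k(r+1)$, we can choose $k$ so large that both this quantity and $\varphi^{o(d)}$ are at most $2^{\delta\nu/3}\operatorname{poly}(\nu)$. Moreover,
$$\varepsilon^{-(1/2-\delta)d}=O\bigl(H^{(1-2\delta)k(r+1)}\bigr)=O\bigl(2^{(1-2\delta)(1+1/r)\nu}\bigr)=O\bigl(2^{(1-\delta)\nu}\bigr).$$
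The total time is $O(2^{(1-\delta/2)\nu})$.

### Part (b)

Let $d\ge\kappa$ be a large constant. After padding, split the Boolean variables into $d$ equal blocks. Put $H=2^{\nu/d}$, and identify assignments with the points of $X=\{0,\dots,H-1\}^d$.

For each set $J$ of $\kappa$ blocks, consider the function on $\{0,\dots,H-1\}^J$ that equals $1$ if all clauses contained in these blocks are satisfied, and $0$ otherwise. Let $f_J$ be its Lagrange interpolant, of degree less than $H$ in each variable. Put
$$f=\sum_Jf_J,\qquad M=\binom d\kappa.$$
On $X$, the polynomial $f$ takes values in $\{0,\dots,M\}$. It equals $M$ exactly at the satisfying assignments. So the constant accuracy $\varepsilon=1/(2M)$ decides satisfiability.

Here $D\le\kappa H$, and hence $D^{(1-\delta)d}=O(2^{(1-\delta)\nu})$. The size of the instance and the time to build it are at most $H^{C\kappa}\operatorname{poly}(\nu)$ for an absolute constant $C$. For large $d$, both this quantity and $\varphi^{o(d)}$ are at most $2^{\delta\nu/3}\operatorname{poly}(\nu)$. The total time is again $O(2^{(1-\delta/2)\nu})$. ∎
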